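# The birational section conjecture for some curves over quadratic, cubic and abelian fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the birational section conjecture for every curve over a quadratic field, real or imaginary, which dominates an elliptic curve over $\mathbb Q$ of analytic rank zero, together with similar results over fields of higher degree.

## §0. Introduction

Let $k$ be a number field and $X$ a curve over $k$. Unless they are called affine or hyperbolic, curves are smooth, projective and geometrically connected. Write $G_F$ for the absolute Galois group of a field $F$. There is an exact sequence
$$1\to G_{\bar k(X)}\to G_{k(X)}\to G_k\to 1. \tag{0.1}$$
A *birational section* of $X$ is a continuous splitting of (0.1). It is *cuspidal* if its image lies in a decomposition group of a point of $X(k)$. The birational form of Grothendieck's section conjecture is the following.

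**Conjecture A.** *Every birational section of $X$ is cuspidal.*

The analogue over $p$-adic fields is a theorem of [Koenigsmann]. Conjecture A is known when $X$ maps non-trivially to an abelian variety whose Mordell–Weil and Tate–Shafarevich groups *over $k$* are finite ([Stoll], [Harari-Stix]). In those cases $X(k)$ is finite. Other results assume more about the section: integrality of its local points ([Stix], [Hoshi]), or a lifting over $k(t)$ ([Bresciani]). The preprint [GL2] reformulates the conjecture over $\mathbb Q$ in terms of two-dimensional Galois representations.

We say that an abelian variety $A$ over $\mathbb Q$ satisfies **(F)** if $A(\mathbb Q)$ is finite and each $\ell$-primary part of its Tate–Shafarevich group is finite. This holds if $A$ is a quotient of some $J_1(n)$ and $L(A,1)\ne0$ ([Kato], Corollary 14.3).

A morphism $f:X\to A_k$ has a trace
$$\operatorname{Tr}f:\operatorname{Res}_{k/\mathbb Q}X\to A .$$
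Over $\overline{\mathbb Q}$ this is the map $\prod_\sigma X^\sigma\to A$, $(x_\sigma)\mapsto\sum_\sigma f^\sigma(x_\sigma)$, where $\sigma$ runs over the embeddings of $k$.

**Theorem B.** *Let $A/\mathbb Q$ satisfy (F), and let $f:X\to A_k$ be a morphism such that all fibres of $\operatorname{Tr}f$ have **dimension at most one**. Then Conjecture A holds for $X$.*

**Corollary C.** *Conjecture A holds for $X$ in each of the following cases.*

*(i) $k$ is **any quadratic field**, and $X$ has a non-constant morphism to $A_k$, where $A/\mathbb Q$ satisfies (F).*

*(ii) $k$ has degree $d$, and $X$ dominates $C_k$, where $C/\mathbb Q$ has genus $\ge2$, its Jacobian satisfies (F), and no line bundle of degree $d$ on $C_{\overline{\mathbb Q}}$ has three independent sections. The last condition is automatic if $k$ is **cubic**.*

*(iii) $k$ is **abelian** over $\mathbb Q$, and $X$ has a non-constant morphism to $A'_k$, where $A'$ is a quotient of some $J_1(n)$ and $L(A',\chi,1)\neq0$ for every non-trivial character $\chi$ of $\operatorname{Gal}(k/\mathbb Q)$.*

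In (i) nothing is assumed about the rank or the Tate–Shafarevich group over $k$. For example, (i) applies to $y^2=x^3-x$ over every imaginary quadratic field, including $\mathbb Q(\sqrt{-34})$, where its rank is two. In (iii) nothing is assumed about the rank of $A'(\mathbb Q)$.

A birational section $s$ has a local point $x_v\in X(k_v)$ at each finite place $v$ (cf. §1). For each prime $p$ these define a point $x_p=(x_v)_{v\mid p}$ of $(\operatorname{Res}_{k/\mathbb Q}X)(\mathbb Q_p)$. Theorem B is deduced from the following criterion.

**Theorem D.** *If the points $x_p$ all lie on a closed subscheme of $\operatorname{Res}_{k/\mathbb Q}X$ of dimension at most one, then $s$ is cuspidal.*

The case of dimension zero is due to Stoll. For $k=\mathbb Q$ the hypothesis is empty, so Theorem D contains Conjecture A over $\mathbb Q$. We do not prove Conjecture A in general. For $\mathbb P^1$ over a quadratic field, Theorem D shows only that the points $x_p$ of a counterexample would be Zariski dense in the Weil restriction.

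The proof has three steps. Local–global principles for sections allow us to descend to $\mathbb Q$ (§1, §4). Modularity, applied to a complete family of abelian surfaces, then produces an abelian variety (§2). Comparing its reductions with those of a CM fibre gives an integrality property of the local points (§2), from which we conclude as in [Stix] and [Hoshi] (§3). Modularity was applied to finite descent in [Helm-Voloch], and to complete hypergeometric families in [Alpöge].

## §1. Local points and local–global principles

Densities are Dirichlet densities. If $v$ is a place, $G_v$ denotes a decomposition group at $v$.

Let $s$ be a birational section of $X$. For each dense open $V\subseteq X$ it induces a section $s_V$ of $\pi_1(V)\to G_k$. By Koenigsmann's theorem, for every finite place $v$ there is a unique point $x_v\in X(k_v)$ with the following property: for all $V$, the restriction of $s_V$ to $G_v$ is the section of $x_v$ if $x_v\in V$, and is cuspidal at $x_v$ otherwise ([Stix], §2.2.1). We call $x_v$ the *local point* of $s$ at $v$. Local points are compatible with finite extensions of $k$, and with push-forward along finite morphisms of curves.

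A *neighbourhood* of $s$ is a finite cover $X'\to X$ defined by an open subgroup of $G_{k(X)}$ containing $s(G_k)$. Then $s$ is also a birational section of $X'$.

**Lemma 1.1.** *Let $Z\subset X$ be a finite closed subscheme. If $s$ is not cuspidal, the set of places $v$ with $x_v\in Z$ has density zero.*

*Proof.* By [Stix], Theorem B, a birationally liftable section of a hyperbolic curve $V$ is either cuspidal, or has $V$-integral local points at a set of places of density one.

Suppose the set in the statement does not have density zero. Let $X'$ be a neighbourhood of $s$, and apply the cited theorem to a hyperbolic open subset of $X'$ disjoint from the preimage of $Z$. The induced section is cuspidal, so all local points of $s$ on $X'$ equal one point of $X'(k)$. These points are compatible as $X'$ varies. They define a place, with residue field $k$, of the fixed field of $s(G_k)$. Its decomposition group surjects onto $G_k$, and hence equals $s(G_k)$. Thus $s$ is cuspidal. $\square$

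For an abelian variety $A$ write $TA=\prod_\ell T_\ell A$. The Kummer map $A(k_v)\to H^1(G_v,TA)$ is injective at every finite place. The next lemma is a form of the argument of Serre and Chebotarev used in [Stoll], §3, and [Saïdi], Proposition 2.2.

**Lemma 1.2.** *Let $A_1,\dots,A_r$ be abelian varieties over $k$, and let $\xi_j\in H^1(G_k,TA_j)$ be non-zero classes. There is a finite place at which all the $\xi_j$ have non-zero restriction.*

*Proof.* Replace each $\xi_j$ by a non-zero $\ell_j$-adic component. The torsion subgroup of $H^1(G_F,T_\ell A)$ is $A(F)[\ell^\infty]$, both for $F=k$ and for $F=k_v$. So a non-zero torsion class is non-zero at every finite place, and we may assume that all $\xi_j$ have infinite order.

Put $A=\prod A_j$, $m=\prod\ell_j$ and $k_\infty=k(A[m^\infty])$. Each $\ell$-adic Galois image contains an open subgroup of the homotheties ([Bogomolov]). The group $\operatorname{Gal}(k_\infty/k(A[m]))$ is the product of its pro-$\ell$ images. Hence $\operatorname{Gal}(k_\infty/k)$ has a central element acting on each $T_\ell A$, $\ell\mid m$, by a scalar other than $1$. By Sah's lemma, $H^1(\operatorname{Gal}(k_\infty/k),T_{\ell_j}A_j)$ is torsion.

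It follows that $\xi_j$ restricts to a non-zero homomorphism $G_{k_\infty}\to T_{\ell_j}A_j$. Its kernel has infinite index, hence Haar measure zero. Choose $g\in G_{k_\infty}$ outside all these kernels, and a power $n$ of $m$ such that $\xi_j(g)\not\equiv0\bmod n$ for all $j$.

Choose cocycles representing the $\xi_j$. Let $k'/k$ be a finite Galois extension through which $A[n]$ and these cocycles modulo $n$ factor. By Chebotarev's theorem, some unramified place $v$ has Frobenius $g|_{k'}$. Then $G_v$ acts trivially on $A[n]$, and each $\xi_j\bmod n$ is a non-zero homomorphism on $G_v$. $\square$

The following fact is well known.

**Lemma 1.3.** *Let $U$ be a hyperbolic curve over $k$, with geometric fundamental group $\Delta$, and let $\tau$ be a section of $\pi_1(U)\to G_k$. The centraliser of $\tau(G_k)$ in $\Delta$ is trivial.*

*Proof.* Suppose $\delta\neq1$ centralises $\tau(G_k)$. Choose an open characteristic subgroup $\Delta''$ with $\delta\notin\Delta''$, and put $\Delta'=\langle\delta\rangle\Delta''$. Then $\Delta'\cdot\tau(G_k)$ defines a cover $U'$ of $U$ over $k$. The image of $\delta$ in $\Delta'^{\rm ab}$ is Galois invariant. It is non-zero because $\Delta'/\Delta''$ is cyclic.

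But $\Delta'^{\rm ab}$ is the Tate module of the generalised Jacobian of $U'$. That semi-abelian variety has finitely many $k$-rational torsion points, so its Tate module has no non-zero invariants. $\square$

We use the following local–global principle ([Porowski], Theorem 1.1), proved earlier for the prosolvable fundamental group of a proper curve in [Saïdi]:

*Two sections of the fundamental group of a hyperbolic curve over a number field, which are locally conjugate at a set of places of density one, are conjugate under the geometric fundamental group.*

**Proposition 1.4.** *Let $U$ be a hyperbolic curve over $\mathbb Q$, let $N/\mathbb Q$ be a finite Galois extension, and let $\tau$ be a section of $\pi_1(U_N)\to G_N$. Let $\mathcal P$ be a set of primes such that the places of $N$ above $\mathcal P$ have density one. Assume that for each $p\in\mathcal P$ there is $u_p\in U(\mathbb Q_p)$ such that $\tau|_{G_w}$ is the section of $u_p$ for all $w\mid p$. Then $\tau$ extends to a section of $\pi_1(U)\to G_{\mathbb Q}$.*

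*Proof.* Let $\gamma\in\pi_1(U)$ lie above $\sigma\in G_{\mathbb Q}$. Define a section over $N$ by
$$\tau^\gamma(g)=\gamma\,\tau(\sigma^{-1}g\sigma)\,\gamma^{-1}.$$
Its restriction at $w$ is the transport by $\sigma$ of the restriction of $\tau$ at $\sigma^{-1}w$. If $w\mid p$ and $p\in\mathcal P$, this is again the section of $u_p$, since $u_p$ is defined over $\mathbb Q_p$. By the local–global principle, $\tau^\gamma$ and $\tau$ are conjugate under the geometric fundamental group $\Delta$.

Therefore the normaliser $H$ of $\tau(G_N)$ in $\pi_1(U)$ surjects onto $G_{\mathbb Q}$. An element of $H\cap\Delta$ centralises $\tau(G_N)$, so it is trivial by Lemma 1.3. The inverse of $H\xrightarrow{\sim}G_{\mathbb Q}$ extends $\tau$. $\square$

## §2. A complete family of abelian surfaces

Let $\omega$ be a primitive cube root of unity, let $K=\mathbb Q(\omega)$, and let $E$ be the elliptic curve over $\overline{\mathbb Q}$ with $j$-invariant $0$. From now on $U=\mathbb P^1_{\mathbb Q}\setminus\{0,1,\infty\}$, with coordinate $u$. Consider the family of genus three curves
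$$C_u:\quad y^3=x^4+2x^2+u$$
over $U$. Let $P\to U$ be the Prym scheme of the involution $x\mapsto -x$. It is a polarised family of abelian surfaces. These surfaces are studied in [Laga-Shnidman]; we check directly the properties that we need.

The action of $\mu_3$ on $y$ preserves the polarisation, and makes $\mathbb Z[\omega]$ act on $P$ over $K$. The invariant differentials of $P_u$ are spanned by $dx/y$ and $dx/y^2$. So $\omega$ has the two eigenvalues $\omega,\omega^2$ on $\operatorname{Lie}P_u$.

In this section $Y$ is a curve over $\mathbb Q$ with a finite morphism $u:Y\to\mathbb P^1$, étale over $U$, whose ramification indices above $0,1,\infty$ all equal $12$.

**Lemma 2.1.** *The pull-back of $P$ extends to a polarised abelian scheme over $Y$, again denoted $P$. Its geometric fibres above $u=0$ are isogenous to $E^2$, and those above $u=\infty$ are not.*

*Proof.* We work over $\overline{\mathbb Q}$.

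Put $u=t^6$. At $t=0$ we obtain the curve $y^3=x^2(x^2+2)$, of geometric genus two. The substitution $x=t^3x'$, $y=t^2y'$ gives a further component $y'^3=2x'^2+1$, of genus one.

Put $1-u=t^6$. At $t=0$ we obtain $y^3=(x^2+1)^2$, of geometric genus one. The substitutions $x=\pm i+t^3x'$, $y=t^2y'$ give two further components of genus one.

Put $u=t^{-12}$. The substitution $x=t^{-3}x'$, $y=t^{-4}y'$ gives the smooth fibre $y'^3=x'^4+1$.

In each case the genera add up to three, and the models are defined over $\overline{\mathbb Q}[[t]]$. Hence the Jacobian has good reduction, and so does $P$.

Above $u=0$, each of the two components contributes to $P$ an elliptic curve with an action of $\mathbb Z[\omega]$. Above $u=\infty$, the automorphism $x'\mapsto ix'$ acts on the differentials of $P$ by the scalar $i$. So that fibre is the square of the elliptic curve with $j$-invariant $1728$, which is not isogenous to $E$. $\square$

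Let $R$ be an order in $K$. We say that an abelian variety in characteristic zero is *of type $R$* if, geometrically, it has an action of $R$ which is scalar on the Lie algebra. Such an action is central, and the variety is geometrically isogenous to a power of $E$. Conversely, a variety geometrically isogenous to a power of $E$ is of type $R$, where $R$ is the centre of its geometric endomorphism ring.

**Lemma 2.2.** *Up to geometric isomorphism, there are finitely many polarised abelian varieties of type $R$ with given dimension and degree, and they are defined over $\overline{\mathbb Q}$. The points of $Y$ at which $P$ is of type $R$ lie in a finite closed subscheme.*

*Proof.* A complex abelian variety of type $R$ is determined by an $R$-lattice and an embedding of $K$ in $\mathbb C$. There are finitely many $R$-lattices of given rank, by the Jordan–Zassenhaus theorem. An abelian variety has finitely many polarisations of given degree up to automorphisms ([Narasimhan-Nori]). A variety isogenous to a power of $E$ is defined over $\overline{\mathbb Q}$. The last assertion follows because the moduli map of $P$ is non-constant, by Lemma 2.1. $\square$

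For the Serre–Tate theory used below, see [Katz].

**Lemma 2.3.** *Let $p\equiv1\bmod3$, and let $F$ be a finite extension of $\mathbb Q_p$. Let $B,B'$ be abelian varieties over $F$ with good reduction, such that $T_\ell B\simeq T_\ell B'$ as $G_F$-modules for all primes $\ell$.*

*(i) Suppose the geometric special fibre of $B'$ is the reduction of an abelian variety of type $R$. Then the special fibre of $B$ is ordinary, and its canonical lift is of type $R$.*

*(ii) Suppose $B'$ itself is of type $R$. Then $B$ is geometrically isogenous to a power of $E$. If $p$ does not divide the conductor of $R$, then $B$ is of type $R$.*

*Proof.* (i) Let $\bar B,\bar B'$ be the geometric special fibres, with Frobenius endomorphisms $\pi,\pi'$. They are isogenous by Tate's theorem. Both are isogenous to a power of the reduction of $E$, which is ordinary since $p$ splits in $K$. For sufficiently divisible $e$, the centre $K$ of $\operatorname{End}^0(\bar B')$ equals $\mathbb Q(\pi'^e)$.

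Write $\alpha\in R$ as $h(\pi'^e)$, with $h$ a rational polynomial. The quasi-endomorphism $h(\pi^e)$ preserves $T_\ell\bar B$ for all $\ell\ne p$, by the given isomorphisms. On the étale and multiplicative factors of $\bar B[p^\infty]$ it acts by scalars, namely the two images of $\alpha$ in $\mathbb Z_p$. Hence it is an endomorphism.

Thus $R$ acts on $\bar B$, and therefore on its canonical lift. The action on the Lie algebra of the lift is scalar, because the action on the multiplicative factor is scalar.

(ii) Enlarge $F$ so that $R$ acts on $B'$ over $F$. The idempotents of $R\otimes\mathbb Q_p$ split the connected–étale sequence of $B'[p^\infty]$ up to isogeny. They split it exactly if $p$ does not divide the conductor. By Tate's theorem on $p$-divisible groups, the same holds for $B[p^\infty]$. So $B$ is geometrically isogenous, respectively isomorphic, to the canonical lift of $\bar B$. Now apply (i). $\square$

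For the rest of this section, fix a section $\theta$ of $\pi_1(Y)\to G_{\mathbb Q}$ and a number field $N$. We assume that **for every finite place $w$ of $N$, the restriction $\theta|_{G_w}$ is the section of a point $y_w\in Y(N_w)$**. We keep the notation $y_w$ for places of finite extensions of $N$.

Since $Y$ is proper, $P$ spreads out to an abelian scheme over a proper model of $Y$ over some $\mathbb Z[1/m]$. In particular, $P_{y_w}$ has good reduction for all $w\nmid m$.

**Proposition 2.4.** *There are a finite extension $M/N$, an integer $g\geq1$, and an abelian variety $B$ over $M$, such that*
$$T_\ell B\simeq T_\ell(P_{y_w}^{\,g})\quad\text{as }G_w\text{-modules},$$
*for every prime $\ell$ and every finite place $w$ of $M$.*

*Proof.* Let $L_\ell$ be the $\ell$-adic Tate module of a geometric fibre of $P$, with $G_{\mathbb Q}$ acting through $\theta$. Its restriction at a place $w$ of $N$ is $T_\ell P_{y_w}$. So it is unramified almost everywhere and de Rham at $\ell$. At almost all $w$, its Frobenius polynomial is integral and independent of $\ell$, with roots of absolute value $q_w^{1/2}$, where $q_w$ is the norm of $w$.

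*Step 1: a two-dimensional representation.* The space $V=L_\ell\otimes\overline{\mathbb Q}_\ell$ has a symplectic form whose multiplier is the cyclotomic character $\varepsilon$. The eigenspaces $W,W'$ of $\omega$ are Lagrangian. They are preserved by $G_K$, and exchanged by the other elements of $G_{\mathbb Q}$.

The stabiliser of $W$ and $W'$ in $\mathfrak{sp}(V)$ is $\mathfrak{gl}(W)$. The action of $G_{\mathbb Q}$ on its derived algebra gives
$$\bar r:G_{\mathbb Q}\to\operatorname{Aut}(\mathfrak{sl}(W))=\operatorname{PGL}(W),$$
extending the projective representation of $G_K$ on $W$.

Let $c$ be a complex conjugation. The form $(a,b)\mapsto\langle a,cb\rangle$ on $W$ is non-degenerate, and it is symmetric since $\varepsilon(c)=-1$. The element $c$ acts on $\mathfrak{sl}(W)$ as minus the transpose for this form. Hence $\bar r(c)\ne1$.

The obstruction to lifting $(\bar r,\varepsilon)$ along $\operatorname{GL}_2\to\operatorname{PGL}_2\times\mathbb G_m$ lies in $H^2(G_{\mathbb Q},\{\pm1\})$. By Tate's theorem $H^2(G_{\mathbb Q},\mathbb Q/\mathbb Z)=0$ ([Serre], §6), it vanishes after enlarging $\{\pm1\}$ to a finite group of scalars. So $\bar r$ has a continuous lift $r_\ell$ such that $\varepsilon^{-1}\det r_\ell$ has finite order. This lift is odd, since $\bar r(c)\neq1$.

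Both eigenvalues of $\omega$ occur in $\operatorname{Lie}P$, so $W$ has Hodge–Tate weights $\{0,1\}$ at every embedding. The character $\varepsilon^{-1}\det W$ thus has all weights zero, and has finite order by class field theory. Consequently $r_\ell|_{G_K}$ is a twist of $W$ by a character of finite order. Since $W'\simeq W^\vee\otimes\varepsilon$, we have
$$V\simeq r_\ell\oplus r_\ell\quad\text{on an open subgroup of }G_{\mathbb Q}.\tag{2.1}$$

In particular $r_\ell$ is unramified almost everywhere, and de Rham with weights $\{0,1\}$. It is irreducible. Indeed, a de Rham character of $G_{\mathbb Q}$ is a power of $\varepsilon$ times a character of finite order, so its Frobenius values cannot have absolute value $q_w^{1/2}$. By (2.1), $V$ is semisimple on every open subgroup of $G_{\mathbb Q}$.

*Step 2: modularity.* For $\ell\ge5$, a continuous, irreducible, odd two-dimensional $\ell$-adic representation of $G_{\mathbb Q}$, unramified almost everywhere and de Rham with distinct weights, comes from a cuspidal eigenform up to twist. This is [Pan], Theorem 1.0.4, which completes work of Skinner–Wiles, Kisin, Emerton, Khare–Wintenberger and others.

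Hence $r_5$ is a constituent of $V_5(A_f)\otimes\overline{\mathbb Q}_5$, where $A_f$ is the abelian variety of a newform $f$ of weight two. Put $g=\dim A_f$.

Choose $M\supseteq N$ such that (2.1) holds on $G_M$ for $\ell=5$. The Frobenius polynomials of $r_5|_{G_M}$ are then rational. Those of the other constituents of $V_5(A_f)$ are their Galois conjugates, so they are the same polynomials. Thus $B=(A_f^2)_M$ and $P_{y_w}^{\,g}$ have the same Frobenius polynomial at almost all $w$. By Chebotarev's theorem and semisimplicity,
$$V_\ell B\simeq L_\ell^{\,g}\otimes\mathbb Q_\ell\quad\text{as }G_M\text{-modules, for all }\ell .$$

*Step 3: lattices.* For almost all $\ell$, the image of $\mathbb Z_\ell[G_M]$ in $\operatorname{End}(T_\ell B)$ is the full commutant of $\operatorname{End}(B)$. This is due to Faltings; see [Deligne], §2. For almost all $\ell$ this commutant is a maximal order. Two lattices over a maximal $\mathbb Z_\ell$-order with the same span are isomorphic. So $T_\ell B\simeq L_\ell^{\,g}$ for almost all $\ell$. Replacing $B$ by an isogenous variety, we obtain the same at the remaining primes. $\square$

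Let $\Sigma$ be the set of places of $N$ whose residue characteristic is $\equiv1\bmod3$.

**Proposition 2.5.** *At least one of the following holds.*

*(a) There is a finite closed subscheme of $Y$ containing $y_w$ for almost all $w\in\Sigma$.*

*(b) We have $u(y_w)\neq0$ for all $w\in\Sigma$, and $u(y_w)$ reduces to $0$ modulo $w$ for only finitely many $w\in\Sigma$.*

*Proof.* Let $B$ be as in Proposition 2.4. For each $w\in\Sigma$ choose a place of $M$ above it.

Suppose first that $B$ is geometrically isogenous to a power of $E$, hence of some type $R$. For almost all $w\in\Sigma$, Lemma 2.3(ii) shows that $P_{y_w}^{\,g}$ is of type $R$. The action of $R$ is central, so $P_{y_w}$ is of type $R$. Lemma 2.2 gives (a).

Suppose now that $B$ is not geometrically isogenous to a power of $E$. By Lemma 2.1, there is an order $R_0$ such that all fibres of $P$ above $u=0$ are of type $R_0$.

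If $u(y_w)=0$ for some $w\in\Sigma$, then $P_{y_w}^{\,g}$ is of type $R_0$. It has potentially good reduction, and so does $B$ by the Néron–Ogg–Shafarevich criterion. Lemma 2.3(ii), applied over a finite extension of $M_w$, contradicts our assumption on $B$.

Finally, suppose that $u(y_w)$ reduces to $0$ for infinitely many $w\in\Sigma$. For almost all of these, the geometric special fibre of $P_{y_w}$ is the reduction of a fibre above $u=0$. By Lemma 2.3(i), the canonical lift of the reduction of $B$ is of type $R_0$.

Fix a polarisation $\lambda$ of $B$. Its reduction lifts to the canonical lift. Let $\mathcal A$ be the coarse moduli scheme over $\mathbb Z$ of polarised abelian varieties with the dimension and degree of $(B,\lambda)$. By Lemma 2.2, the varieties of type $R_0$ define finitely many closed points of $\mathcal A_{\mathbb Q}$. We have shown that the closure in $\mathcal A$ of the point $(B,\lambda)$ meets the closure of one of them in infinitely many characteristics. These two irreducible one-dimensional subschemes therefore coincide. So $B$ is of type $R_0$, a contradiction. This proves (b). $\square$

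## §3. Birational sections whose local points are defined over $\mathbb Q$

**Proposition 3.1.** *Let $N$ be a number field and $t$ a birational section of $\mathbb P^1_N$. Assume that for every prime $p$ there is a point $c_p\in\mathbb P^1(\mathbb Q_p)$ which is the local point of $t$ at every place above $p$. Then $t$ is cuspidal.*

By Lemma 1.1 we may enlarge $N$, so we assume that it is Galois over $\mathbb Q$. Let $z$ be the coordinate on $\mathbb P^1$.

**Lemma 3.2.** *Suppose $t$ is not cuspidal, and let $h\in\mathbb Q(z)$ be non-constant. Then $h(c_p)\ne0$ for all $p\equiv1\bmod 3$, and $h(c_p)\in p\mathbb Z_p$ for only finitely many such $p$.*

*Proof.* The birational section $h_*t$ has local points $h(c_p)$. It induces a section $\tau$ of $\pi_1(U_N)\to G_N$. By Lemma 1.1, the places of $N$ at which $h(c_p)\in U$ have density one. By Proposition 1.4, $\tau$ extends to a section $\tau_0$ of $\pi_1(U)\to G_{\mathbb Q}$.

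Let $\Delta$ be the geometric fundamental group of $U$. The open subgroup
$$\ker\big(\Delta\to\Delta^{\rm ab}/12\big)\cdot\tau_0(G_{\mathbb Q})$$
defines a geometrically connected cover of $U$ over $\mathbb Q$. Its completion $Y$ is a twisted Fermat curve of degree $12$, with ramification indices $12$ above $0,1,\infty$.

The section $\tau_0$ induces a section $\theta$ of $\pi_1(Y)\to G_{\mathbb Q}$. The curve $Y_N$ is a neighbourhood of $h_*t$. So for every place $w\mid p$ of $N$, the restriction $\theta|_{G_w}$ is the section of a point $y_w\in Y(N_w)$ above $h(c_p)$.

Proposition 2.5 therefore applies. In case (a), the points $c_p$ would lie in a finite subscheme at a set of places of $N$ of positive density, contrary to Lemma 1.1. So (b) holds, and this is the assertion. $\square$

*Proof of Proposition 3.1.* Suppose $t$ is not cuspidal, and put
$$h=\frac{z^2+z+1}{z^2+3}.$$
The zeros and poles of $h$ have residue field $\mathbb Q(\sqrt{-3})$. If $p\not\equiv1\bmod3$, it follows that $h(c_p)\in\mathbb Q_p^\times$, and that $h(c_p)\in\mathbb Z_p^\times$ when $p\geq5$. For $p\equiv1\bmod 3$ we apply Lemma 3.2 to $h$ and to $1/h$. We conclude that
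$$h(c_p)\in\mathbb Q_p^\times\ \text{ for all }p,\qquad h(c_p)\in\mathbb Z_p^\times\ \text{ for almost all }p.\tag{3.1}$$

The section of $\pi_1(\mathbb G_{m,N})$ induced by $h_*t$ is a class in $H^1(G_N,\widehat{\mathbb Z}(1))$. Its restriction at $w\mid p$ is the Kummer class of $h(c_p)$. Let
$$\kappa\in H^1(G_{\mathbb Q},\widehat{\mathbb Z}(1))=\varprojlim_m\ \mathbb Q^\times/\mathbb Q^{\times m}$$
be its corestriction. The restriction of $\kappa$ at $p$ is the class of $h(c_p)^{n}$, where $n=[N:\mathbb Q]$.

An element of this projective limit is determined by its sign and by its valuations, which lie in $\widehat{\mathbb Z}$. By (3.1), the valuations of $\kappa$ are integers, and almost all are zero. Hence $\kappa$ is the class of a rational number $a$.

Since $\mathbb Q_p^\times$ embeds in its profinite completion, $h(c_p)^n=a$ for all $p$. So the $c_p$ lie in a finite subscheme of $\mathbb P^1$, contrary to Lemma 1.1. $\square$

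## §4. Proofs of Theorems B and D

*Proof of Theorem D.* Let $Z\subseteq\operatorname{Res}_{k/\mathbb Q}X$ be a reduced closed subscheme of dimension at most one containing all $x_p$. Suppose that $s$ is not cuspidal.

We may replace $X$ by a neighbourhood of $s$, and $Z$ by its preimage. So we may assume that $X$ has positive genus. (If $X$ has genus zero, use the maximal geometrically abelian cover of exponent three of a hyperbolic open subset, twisted by $s$ as in Lemma 3.2.)

Let $N$ be a finite Galois extension of $\mathbb Q$ containing $k$; we shall enlarge it finitely many times. Write
$$(\operatorname{Res}_{k/\mathbb Q}X)_N=X_1\times\dots\times X_d,$$
where the $X_i$ are the conjugates of $X$ and $X_1=X_N$. The section $s$ gives birational sections $s_i$ of the $X_i$. Their local points at a place $w\mid p$ satisfy
$$(x_{1,w},\dots,x_{d,w})=x_p.$$
By Lemma 1.1, the points $x_{1,w}$ do not all lie in one finite subscheme.

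*Step 1: lifting $s_1$ to $Z$.* We may assume that the irreducible components of $Z_N$ are geometrically irreducible. Consider the normalisations $C$ of the components which dominate $X_1$. Let $D\subset X_1$ be the finite set consisting of the branch points of the maps $C\to X_1$ and the images of the other components. We may assume that $D$ consists of $N$-rational points.

For each $C$, the group $s_1(G_N)$ acts on the finite set of $N(X_1)$-embeddings of $N(C)$ in an algebraic closure of $N(X_1)$. Enlarge $N$ so that these actions are trivial. Each embedding then defines a birational section of $C$ lifting $s_1$. Let $\mathcal T$ be the finite set of sections so obtained, as $C$ varies.

If $x_{1,w}\notin D$, the geometric fibre of $C\to X_1$ above $x_{1,w}$ is identified with this set of embeddings. Each point of that fibre is the local point of the corresponding section. Hence, for every finite place $w$,
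$$x_{1,w}\in D,\quad\text{or}\quad \text{there is }t\in\mathcal T\text{ with }\operatorname{pr}_i(t_w)=x_{i,w}\text{ for all }i.\tag{4.1}$$
Here $t_w$ is the local point of $t$.

*Step 2: one lift works at all places.* Enlarge $N$ so that each $X_i$ has a rational point, and use it to embed $X_i$ in its Jacobian $J_i$. The sections $s_i$ and $t\in\mathcal T$ define classes $[s_i]$ and $[\operatorname{pr}_it]$ in $H^1(G_N,TJ_i)$. Their restrictions at $w$ are the Kummer classes of $x_{i,w}$ and $\operatorname{pr}_i(t_w)$. Each $b\in D$ has a Kummer class $[b]$, and $[s_1]\neq[b]$ because the $x_{1,w}$ are not all equal to $b$.

Suppose that for every $t\in\mathcal T$ there is an index $i(t)$ with $[\operatorname{pr}_{i(t)}t]\neq[s_{i(t)}]$. By Lemma 1.2, there is a place at which all the classes
$$[s_1]-[b]\quad(b\in D),\qquad [s_{i(t)}]-[\operatorname{pr}_{i(t)}t]\quad(t\in\mathcal T)$$
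are non-zero. This contradicts (4.1).

So there is a single $t\in\mathcal T$, on some $C$, with $[\operatorname{pr}_it]=[s_i]$ for all $i$. The local Kummer maps are injective. Hence the image of $t_w$ in $Z$ is $x_p$, for every $p$ and every $w\mid p$.

*Step 3: conclusion.* Since $Z$ is projective of dimension at most one, there is a finite morphism $h:Z\to\mathbb P^1$ over $\mathbb Q$. The push-forward of $t$ along $C\to Z_N\to\mathbb P^1_N$ has local point $h(x_p)\in\mathbb P^1(\mathbb Q_p)$ at every $w\mid p$. By Proposition 3.1 it is cuspidal. So all the $t_w$ lie in one fibre of $C\to\mathbb P^1_N$, and the points $x_{1,w}$ lie in a finite subscheme. This is a contradiction. $\square$

*Proof of Theorem B.* Let $s$ be a birational section of $X$. Its image under $f$ is a class in $H^1(G_k,TA)$, whose restriction at a finite place $v$ is the Kummer class of $f(x_v)$.

Let $\xi\in H^1(G_{\mathbb Q},TA)$ be twice its corestriction. The restriction of $\xi$ at $p$ is the Kummer class of $2(\operatorname{Tr}f)(x_p)$. Its restriction at the real place is zero. So $\xi$ lies in the projective limit of the $n$-Selmer groups of $A$.

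This limit is an extension of the Tate module of the Tate–Shafarevich group by $A(\mathbb Q)\otimes\widehat{\mathbb Z}$. It is finite by (F). Hence there is an integer $m\ge1$ with $m(\operatorname{Tr}f)(x_p)=0$ for all $p$. The points $x_p$ therefore lie on $(\operatorname{Tr}f)^{-1}(A[m])$, which has dimension at most one. By Theorem D, $s$ is cuspidal. $\square$

*Proof of Corollary C.* (i) The trace is a non-constant morphism from a geometrically irreducible surface. So its fibres have dimension at most one.

(ii) Let $A$ be the Jacobian of $C$, and let $g$ be the genus of $C$. Compose $X\to C_k$ with $x\mapsto(2g-2)[x]-K_C$. Geometrically, the trace factors as
$$\prod_\sigma X^\sigma\to\operatorname{Sym}^dC\to\operatorname{Pic}^d_C\to A .$$
The first and last maps are finite. The fibres of the middle map are complete linear systems of degree $d$, which have dimension at most one by hypothesis. For $d=3$ the hypothesis follows from the theorems of Riemann–Roch and Clifford.

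(iii) Put $A=(\operatorname{Res}_{k/\mathbb Q}A'_k)/A'$. By [Kato], Corollary 14.3, the $\chi$-part of the Selmer group of $A'$ over $k$ is finite whenever $L(A',\chi,1)\neq0$. Applying this to all $\chi\ne1$ shows that $A$ satisfies (F).

Let $f':X\to A'_k$ be non-constant. Let $f:X\to A_k$ be obtained by viewing $A'_k$ as the factor of $(\operatorname{Res}_{k/\mathbb Q}A'_k)_k$ indexed by the identity. Then $\operatorname{Tr}f$ sends $(x_\sigma)$ to $(f'^\sigma(x_\sigma))_\sigma$ modulo the diagonal. On any fibre, one coordinate $x_\sigma$ determines the others up to finitely many choices. So the fibres have dimension at most one, and Theorem B applies. $\square$
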